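# The Ozsváth–Szabó and Seiberg–Witten invariants of four-manifolds agree modulo two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Heegaard Floer mixed invariants of every closed oriented smooth 4-manifold with $b^+\ge 2$ equal its Seiberg–Witten invariants modulo 2. This is the conjecture of Ozsváth and Szabó with $\mathbb Z/2$ coefficients. It follows that the mod 2 Seiberg–Witten invariants are algorithmically computable. The proof recovers the ranks of 2-handle cobordism maps from the graded Floer groups of auxiliary 3-manifolds, for which the two theories are known to agree.

## 1. Introduction

Let $X$ be a closed, connected, oriented smooth 4-manifold with $b^+(X)\ge2$, and let $\mathfrak s$ be a spin$^c$ structure. Put $\mathbb F=\mathbb Z/2$ and $\mathbb A(X)=\mathbb F[U]\otimes\Lambda^*(H_1(X)/\mathrm{Tors})$. The mod 2 Seiberg–Witten invariant $SW_{X,\mathfrak s}$ and the Heegaard Floer mixed invariant $\Phi_{X,\mathfrak s}$ are both linear maps $\mathbb A(X)\to\mathbb F$. Ozsváth and Szabó [OS06] conjectured that the two invariants agree, over $\mathbb Z$ and up to sign.

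**Previous results.** The Heegaard Floer and monopole Floer *groups* of a 3-manifold are isomorphic. This was proved by Kutluhan–Lee–Taubes [KLT], and independently by Colin–Ghiggini–Honda [CGH] using work of Taubes [T10]. These isomorphisms are not known to commute with general cobordism maps.

In dimension four, agreement was known where both sides could be computed separately. Examples are canonical classes of symplectic manifolds [T94, OS04] and knot surgeries on elliptic surfaces [FS98, Mk]. Zemke [Z18] expressed the mixed invariants of manifolds with a non-separating cut as Lefschetz numbers, which for $Y\times S^1$ matches Baldridge's computation [B]. He notes there that an equivalence of the four-dimensional theories is expected. Manolescu's 2026 survey [M] records the conjecture as open.

**New results.**

**Theorem A.** *For every $X$ as above, every $\mathfrak s$ and every $\zeta\in\mathbb A(X)$,*
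$$\Phi_{X,\mathfrak s}(\zeta)=SW_{X,\mathfrak s}(\zeta)\quad\text{in }\mathbb Z/2 .$$

No assumption on $\pi_1(X)$, on handle decompositions, or on simple type is made.

Call a cobordism $W:Y\to Y'$ *regular* if it is built from 2-handles and the inclusion of each end is an isomorphism on $H_1(\,\cdot\,;\mathbb Q)$. For example, every 2-handle cobordism between rational homology spheres is regular.

**Theorem B.** *Let $W$ be regular, and let $\mathfrak t$ be a spin$^c$ structure on $W$ that is torsion on the ends. Over $\mathbb F$, the maps induced by $(W,\mathfrak t)$ on $HF^-$ and on $\widehat{HM}$ have the same rank in every degree. The same holds for $HF^+$ and $\widecheck{HM}$.*

Manolescu, Ozsváth and Thurston [MOT] compute the mod 2 mixed invariants combinatorially from grid diagrams. Theorem A therefore gives:

**Corollary C.** *The mod 2 Seiberg–Witten invariants of closed 4-manifolds with $b^+\geq2$ are algorithmically computable.*

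Results also pass in the other direction. For example, $\Phi_{X,\mathfrak s}=0$ whenever $X$ admits a metric of positive scalar curvature.

We do not prove the integral form of the conjecture, and we do not construct a natural isomorphism between the two Floer functors.

**Method.** The dimensions of the groups in an exact triangle determine the ranks of its maps. Two difficulties separate this remark from Theorem B. First, the maps in the surgery triangle are sums over spin$^c$ structures; §§3–5 separate the terms. Second, the ranks of several maps do not determine the rank of their composite. In §§6–7 we show that, in any given degree, the map of a regular cobordism is the map of a *single* 2-handle, up to isomorphisms of source and target. In §8 we express the closed invariant as such a rank.

## 2. The results used

All 3-manifolds are closed, connected and oriented, and all cobordisms are connected. We write $W_1\cup W_2$ for $W_1$ followed by $W_2$. We write $W^\vee:-Y'\to-Y$ for $W:Y\to Y'$ turned around.

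### 2.1. Properties of both theories

Let $R=\mathbb F[[U]]$. The triple $(H^-,H^\infty,H^+)$ denotes either $(HF^-,HF^\infty,HF^+)$ or $(\widehat{HM},\overline{HM},\widecheck{HM})$, with the first two groups completed in $U$.

**(F1)** $H^-(Y,\mathfrak y)$ is a finitely generated $R$-module, $H^\infty=U^{-1}H^-$, and there is an exact triangle $H^-\to H^\infty\to H^+\xrightarrow{\delta}H^-$. For torsion $\mathfrak y$ the groups are $\mathbb Q$-graded, with $\deg U=-2$ and $\deg\delta=-1$.

**(F2)** A spin$^c$ cobordism induces module maps $F_{W,\mathfrak t}$ commuting with this triangle. They are invariant under diffeomorphisms rel boundary, and cylinders induce the identity. The composite $F_{W_2,\mathfrak t_2}F_{W_1,\mathfrak t_1}$ is the sum of $F_{W_1\cup W_2,\mathfrak t}$ over all $\mathfrak t$ extending $\mathfrak t_1$ and $\mathfrak t_2$. For fixed $W$ and $m$, all but finitely many $F^-_{W,\mathfrak t}$ have image in $U^mH^-$. When $\mathfrak t$ is torsion on the ends, the degree is $(c_1(\mathfrak t)^2-2\chi(W)-3\sigma(W))/4$.

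**(F3)** For torsion $\mathfrak y$, the groups $H^+(Y,\mathfrak y)$ and $H^-(-Y,\mathfrak y)$ are dual degree by degree, and $F_W^+$ is adjoint to $F^-_{W^\vee}$.

**(F4)** Blowing up, with $\langle c_1,E\rangle=2j-1$ on the exceptional sphere, multiplies the map by $U^{j(j-1)/2}$.

**(F5)** For a knot in $Y$ with framing $\nu$ there is an exact triangle
$$H^-(Y)\to H^-(Y_\nu)\to H^-(Y_{\nu+1})\to H^-(Y).$$
Its maps are the 2-handle maps, summed over all spin$^c$ structures.

**(F6)** $F^\infty_{W,\mathfrak t}=0$ if $b^+(W)>0$. It is an isomorphism if $W$ is a rational homology cobordism between rational homology spheres.

**(F7)** If $b^+(W)\ge2$ there is a map $F^{\rm mix}_{W,\mathfrak t}:H^-(Y)\to H^+(Y')$. Suppose $W=W_1\cup W_2$ and spin$^c$ structures glue uniquely along the cut. Then
$$F^{\rm mix}_W=\begin{cases}F^{\rm mix}_{W_2}F^-_{W_1}&\text{if }b^+(W_2)\ge2,\\ F^+_{W_2}F^{\rm mix}_{W_1}&\text{if }b^+(W_1)\ge2,\\ F^+_{W_2}\,\delta^{-1}F^-_{W_1}&\text{if }b^+(W_1),\,b^+(W_2)\ge1.\end{cases}$$
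For $W=X\setminus(B^4\sqcup B^4)$, the coefficient of the bottom generator in $F^{\rm mix}_{W,\mathfrak s}(U^k)$ is $\Phi_{X,\mathfrak s}(U^k)$, respectively $SW_{X,\mathfrak s}(U^k)$.

For Heegaard Floer homology see [OS06, §§3, 7–9], [OS03, §9], [OS05, §4] and [MO, §2]. Naturality and independence of base paths are proved in [JTZ, Z26]. The formulas in (F7) follow from independence of the admissible cut, by cutting along a neighborhood of a surface of positive square. For monopole Floer homology see [KM, §§3, 22–28, 39] and [KMOS, Theorem 2.4]. We shift the monopole gradings to match the Heegaard Floer conventions.

The only link between the theories that we use is the following.

**(I)** For torsion $\mathfrak y$, the graded modules $H^\pm(Y,\mathfrak y)$ of the two theories are isomorphic.

This is [CGH, T10], with absolute gradings by [HR, Ra, CG]; see also [KLT].

Call a spin$^c$ cobordism with torsion ends *invertible* if it induces an isomorphism on $H^-$. By (F1) it then induces isomorphisms on all three groups, and by (F3) $W^\vee$ is also invertible. Every choice of a large parameter below is made for both theories at once.

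### 2.2. Regular cobordisms

A 2-handle cobordism is regular exactly when its attaching circles are rationally null-homologous and their rational linking matrix is nonsingular. Capping the cores with rational Seifert chains gives a basis of $H_2(W;\mathbb Q)$ modulo the radical of the intersection form. We denote the capped core of the handle along $K$ by $K$ again. "Negative definite" refers to this quotient.

*Spin$^c$ structures on regular cobordisms are always taken to be torsion on one end, and hence on both.* Restriction from $H^1(W;\mathbb Z)$ to either end is an isomorphism. So spin$^c$ structures glue uniquely along an end of a regular cobordism, and the composition law then has one term.

Let $K\subset Y$ be an oriented, rationally null-homologous knot. Identify framings with their self-linking numbers $\nu\in\mathbb Q$. Let $W_\nu:Y\to Y_\nu$ be the trace of surgery, and let $W'_\nu:Y_\nu\to Y$ be the same manifold with the opposite orientation.

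A spin$^c$ structure on $W_\nu$ that is torsion on $Y$ is determined by its restriction $\mathfrak y$ and by $c=\langle c_1,K\rangle$. We record it as
$$\xi=(\mathfrak y,a),\qquad a=a(\xi)=(c+\nu)/2 .$$
For fixed $\mathfrak y$, the number $a$ ranges over a coset of $\mathbb Z$ that does not depend on $\nu$. Let $\Xi$ be the set of these pairs. Write $f_{\nu,\xi}$ and $g_{\nu,\xi}$ for the corresponding maps of $W_\nu$ and $W'_\nu$ on $H^-$.

Put $t\xi=(\mathfrak y,a+1)$. Let $\tau_\nu:\Xi\to\Xi$ add the Poincaré dual of the core disk. It raises $a$ by $\nu$, and $\tau_{\nu+1}=t\tau_\nu$. For $\nu\neq0$, the torsion spin$^c$ structures on $Y_\nu$ are the $\tau_\nu$-orbits $[\xi]_\nu$, and
$$\deg f_{\nu,\xi}=\frac{(2a-\nu)^2}{4\nu}-\frac{2+3\operatorname{sgn}\nu}{4},\qquad \deg g_{\nu,\xi}=-1-\deg f_{\nu,\xi}.\tag{1}$$

### 2.3. The Heegaard Floer mapping cone

For $\xi=(\mathfrak y,a)$, let $\mathcal B_\xi=CF^-(Y,\mathfrak y)$. Let $\mathcal A_\xi$ be its subcomplex $\{i<0,\ j<a\}$ for the knot filtration. There are chain maps
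$$v:\mathcal A_\xi\to\mathcal B_\xi,\qquad h:\mathcal A_\xi\to\mathcal B_{\tau_\lambda\xi}$$
of degrees $0$ and $-2a$. The first is inclusion. The second is inclusion into $\{j<a\}$ followed by a homotopy equivalence.

Let $\lambda\ne0$ and $\xi_k=\tau_\lambda^k\xi$. For $n\gg0$, the group $HF^-(Y_\lambda,[\xi]_\lambda)$ is the homology of the cone of
$$v+h:\bigoplus_{|k|\le n}\mathcal A_{\xi_k}\longrightarrow\bigoplus_k\mathcal B_{\xi_k}.$$
The second sum is over $-n\le k\le n+1$ if $\lambda<0$, and over $-n<k\le n$ if $\lambda>0$. The inclusion of $\mathcal B_\xi$ induces $f_{\lambda,\xi}$, and this fixes the grading. See [OS08, Theorem 1.1] and [OS11, Theorem 6.1], and [HL, Theorem 1.1] and its proof for arbitrary $Y$. We also use the Künneth formula for knot Floer complexes [OS11, §5].

Let $x(K)\ge0$ be the infimum of the Thurston norm, in the exterior of $K$, over rational classes that pair to $1$ with the meridian. The adjunction inequality says that $\widehat{HFK}(Y,K,\mathfrak y)$ is supported in Alexander gradings of absolute value at most $(x(K)+1)/2$. See [N], and [J] for the general sutured inequality. Hence
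$$v\text{ is a quasi-isomorphism if }2a>x(K)-1,\quad\text{and}\quad h\text{ is one if }2a<1-x(K).\tag{2}$$

**Lemma 2.1.**

(a) *In Heegaard Floer homology, $(W_\lambda,\xi)$ is invertible if*
$$\lambda<0\quad\text{and}\quad |c|+\lambda+x(K)<1.\tag{3}$$

(b) *There is a constant $C$ with the following property in both theories. For all large $\kappa$ and all $\xi$, the module $H^-(Y_\kappa,[\xi]_\kappa)$ lies in degrees at most $\kappa/4+C$, and $U^C$ kills its torsion.*

*Proof.* (a) We have $2a(\xi_k)=c+(2k+1)\lambda$. By (2), $h$ is a quasi-isomorphism for $k\ge0$ and $v$ is one for $k<0$. So the quotient of the cone by $\mathcal B_\xi$ is acyclic.

(b) Choose the representative $\xi$ with $|a|\le\kappa/2$. By (2), the cone reduces to $\mathcal A_\xi$. Up to grading shift there are finitely many such complexes, which bounds the torsion. By (1), one of $\mathcal B_\xi$ and $\mathcal B_{\tau_\kappa\xi}$ is shifted by at most $\kappa/4$. Since $\mathcal A_\xi$ is a subcomplex of a model for each of them, this bounds the degrees. Now apply (I). ∎

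## 3. Changing the framing by a power of two

Fix $K\subset Y$ and $\lambda\neq0$ as above. Let $r$ be a power of $2$ with $\kappa=\lambda+r>0$. We derive, in either theory, an exact triangle relating $Y_\lambda$, $Y_\kappa$ and $r$ copies of $Y$. In Heegaard Floer homology such a triangle is due to Ozsváth and Szabó [OS08, §3]. Deriving surgery formulas from formal properties is in the spirit of Li and Ye [LY].

We need a version of the Fintushel–Stern sphere relation [FS95].

**Lemma 3.1.** *Let $S\subset W$ be an embedded sphere of square $-r$. Suppose $\mathfrak t$ is torsion on the incoming end $Z$ and $\langle c_1(\mathfrak t),S\rangle=(2k+1)r$. Then $\mathfrak t$ and $\mathfrak t+(2k+1)PD[S]$ induce the same map on $H^-$.*

*Proof.* Tubing a neighborhood of $S$ to $Z$ shows that $W$ begins with the trace of $(-r)$-surgery on an unknot. The two spin$^c$ structures agree on the rest of $W$. Let $\phi_k$ be the map of this trace with $\langle c_1,S\rangle=(2k+1)r$. It suffices to show $\phi_k=\phi_{-1-k}$.

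Apply the same decomposition to the sphere $E_1+\dots+E_r$ in $(Z\times[0,1])\#r\overline{\mathbb{CP}}{}^2$. The spin$^c$ structures with all $\langle c_1,E_i\rangle=2k+1$ have the same restriction to the complement of the trace. So (F4) gives a homogeneous map $\psi$ with $\psi\phi_k=U^{rk(k+1)/2}$ for all $k$. In particular $\psi$ is onto. By Lemma 2.1(a) and (I), its source and target have equal dimensions in corresponding degrees. Hence $\psi$ is injective, and the claim follows. ∎

Let $\mathbf H$ and $\mathbf H_\nu$ be the summands of $H^-(Y)$ and $H^-(Y_\nu)$ for the spin$^c$ structures that are torsion on the exterior of $K$. For $Y$, and for $\nu\ne0$, these are just the torsion spin$^c$ structures. The triangle (F5) restricts to
$$\mathbf H\xrightarrow{f_\nu}\mathbf H_\nu\xrightarrow{\ \theta\ }\mathbf H_{\nu+1}\xrightarrow{g_{\nu+1}}\mathbf H .\tag{4}$$
Here $\theta$ is induced by a handle along a $(-1)$-framed meridian of $K$. Put
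$$\mathbb B=\bigoplus_{(\mathfrak y,a)\in\Xi/t^r}H^-(Y,\mathfrak y)\cong\mathbf H\otimes\mathbb F[t]/(t^r-1).$$
Define $\tilde f_\nu:\mathbb B\to\mathbf H_\nu$ and $\tilde g_\nu:\mathbf H_\nu\to\mathbb B$ by summing all the $f_{\nu,\xi}$ and all the $g_{\nu,\xi}$. Each term uses the summand of $\mathbb B$ indexed by the class of $\xi$.

**Proposition 3.2.** *The triangle*
$$\mathbb B\xrightarrow{\tilde f_\lambda}\mathbf H_\lambda\xrightarrow{\theta^r}\mathbf H_\kappa\xrightarrow{\tilde g_\kappa}\mathbb B$$
*is exact.*

*Proof.* The cobordism $W_\nu$ followed by the meridional handle is a blow-up of $W_{\nu+1}$. The meridional handle followed by $W'_{\nu+1}$ is a blow-up of $W'_\nu$. In each case the two classes $K$ differ by the exceptional class. So (F2) and (F4) give
$$\theta\tilde f_\nu=\tilde f_{\nu+1}\vartheta,\qquad \tilde g_{\nu+1}\theta=\vartheta\tilde g_\nu,\qquad\text{where }\ \vartheta=\sum_{j\in\mathbb Z}U^{j(j-1)/2}t^j .\tag{5}$$

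Put $z=1+t$. As $r$ is a power of $2$, we have $z^r=t^r-1$ and $z^{r-1}=1+t+\dots+t^{r-1}$. Pairing $j$ with $1-j$ shows that $\vartheta$ is $z$ times a unit. Write $\bar b\in\mathbf H$ for the reduction of $b\in\mathbb B$ modulo $z$. Then
$$\overline{\tilde g_\nu(y)}=g_\nu(y),\qquad \tilde f_\nu(z^{r-1}b)=f_\nu(\bar b).$$

By (5), $\theta^r\tilde f_\lambda=0$ and $\tilde g_\kappa\theta^r=0$. In $W'_\kappa\cup W_\lambda$ the two disks bounded by $K$ form a sphere $S$ of square $-r$. The term $f_{\lambda,(\mathfrak y,a')}\,g_{\kappa,(\mathfrak y,a)}$ has $\langle c_1,S\rangle=2(a'-a)+r$. Thus $\tilde f_\lambda\tilde g_\kappa$ is the sum of the terms for which $\langle c_1,S\rangle$ is an odd multiple of $r$. These cancel in pairs by Lemma 3.1. So the triangle is a complex.

In the following three arguments, $0\le k<r$.

*Exactness at $\mathbf H_\kappa$.* Suppose $\tilde g_\kappa y=0$ and $y=\theta^ky'$. Then $z^k\tilde g_{\kappa-k}y'=0$, so $g_{\kappa-k}y'=0$. By (4), $y'\in\operatorname{im}\theta$. By induction $y\in\operatorname{im}\theta^r$.

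*Exactness at $\mathbf H_\lambda$.* Suppose $\theta^{k+1}y=0$. By (4) and (5),
$$\theta^ky=\tilde f_{\lambda+k}(z^{r-1}b)=\theta^k\tilde f_\lambda(b')$$
for some $b,b'$. Subtract $\tilde f_\lambda(b')$ from $y$ and induct downward on $k$.

*Exactness at $\mathbb B$.* Suppose $\tilde f_\lambda(\vartheta^kb)=0$. Applying $\theta^{r-1-k}$ gives $f_{\kappa-k-1}(\bar b)=0$, so $\bar b=g_{\kappa-k}(y)$ for some $y$. Then $\vartheta^kb-\tilde g_\kappa(\theta^ky)$ lies in $\vartheta^{k+1}\mathbb B$ and in $\ker\tilde f_\lambda$. Induct upward on $k$. ∎

Let $T:Y_\lambda\to Y_\kappa$ be the union of the $r$ meridional handles. Then
$$W_\lambda\cup T=W_\kappa\#r\overline{\mathbb{CP}}{}^2 .$$
Orient the exceptional spheres $E_i$ to meet the core of $W_\lambda$ positively. The capped core of $W_\kappa$ is then $K+\sum E_i$. Extend $\xi$ from $W_\lambda$ so that all $\langle c_1,E_i\rangle=-1$, and let $\mathfrak u_\xi$ be the restriction to $T$. It induces a map
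$$G_\xi:H^-(Y_\lambda,[\xi]_\lambda)\to H^-(Y_\kappa,[\xi]_\kappa).$$

**Proposition 3.3.** *We have $\theta^r=\sum_{\xi\in\Xi}G_\xi$, and*
$$\begin{aligned}\deg f_{\lambda,\xi}+\deg G_\xi+\deg g_{\kappa,\xi}&=-1,\\ \deg f_{\lambda,\tau_\lambda\xi}+\deg G_\xi+\deg g_{\kappa,\tau_\kappa\xi}&=-1 .\end{aligned}\tag{6}$$

*Proof.* A spin$^c$ structure on $T$ is determined by its restriction to $Y_\lambda$ and the values of $c_1$ on the $r$ capped cores. Two consecutive cores, together with the annulus between their attaching circles, form a sphere of square $-2$ in $T$. Its class is $E_i-E_{i+1}$. The Dehn twist in this sphere is the identity on $\partial T$ and exchanges the two corresponding values of $c_1$.

So $F_{T,\mathfrak u}$ is symmetric in the $r$ values. Under cyclic permutation every nontrivial orbit has even size, because $r$ is a power of $2$. Only those $\mathfrak u$ for which all the values are equal survive in $\theta^r$.

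The extensions of such a $\mathfrak u$ over $W_\lambda$ differ by multiples of the Poincaré dual of the core. Adding this class raises each $\langle c_1,E_i\rangle$ by $2$. Hence $\mathfrak u=\mathfrak u_\xi$ for exactly one $\xi$.

The extension with all $\langle c_1,E_i\rangle=-1$ gives $\xi$ on both $W_\lambda$ and $W_\kappa$. The extension with all $\langle c_1,E_i\rangle=1$ gives $\tau_\lambda\xi$ on $W_\lambda$ and $\tau_\kappa\xi$ on $W_\kappa$. These blow-ups do not change degrees, so (6) follows from (1). ∎

## 4. Joint images

The triangle of Proposition 3.2 will be homogeneous only modulo a power of $U$. The next lemma shows that this is enough. For polynomials $p(n)$ in rational powers of $q$, and a fixed $m$, write $\Delta p=p(m+1)-q^{-2}p(m)$.

**Lemma 4.1.** *Let $M_0\to M_1\to M_2\to M_0$ be an exact triangle of finitely generated $R$-modules whose torsion is killed by $U^m$. Suppose each $M_j$ is a direct sum of graded modules indexed by a common set of labels. Suppose that, modulo $U^{m+1}$, the three maps preserve labels and are homogeneous of degrees $0,0,-1$.*

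*Fix a label. For $n=m,m+1$, let $p_j(n)$ be the Poincaré polynomial of that part of $M_j/U^nM_j$, and let $i_j(n)$ be that of the image of the incoming map. Then*
$$(1+q)\Delta i_1=q\Delta p_0+\Delta p_1-\Delta p_2 .$$

*Proof.* Denote all three maps by $\phi$, and let $\mathcal H_j(n)$ be the homology at $M_j/U^nM_j$. We claim that multiplication by $U$ is an isomorphism $\mathcal H_j(m)\to\mathcal H_j(m+1)$.

Suppose $\phi y=U^{m+1}w$. Then $\phi w$ is torsion, so $\phi(U^mw)=0$ and $U^mw=\phi y'$ for some $y'$. Thus $y'$ is a cycle modulo $U^m$, and $y-Uy'\in\ker\phi=\operatorname{im}\phi$. This proves surjectivity.

Suppose $\phi y$ is divisible by $U^m$ and $Uy=\phi w+U^{m+1}w'$. Then $\phi(y-U^mw')$ is both torsion and divisible by $U^m$, so it is zero. Hence $y\in\operatorname{im}\phi+U^mM_j$. This proves injectivity.

The Poincaré polynomials $h_j$ of the $\mathcal H_j$ therefore satisfy $\Delta h_j=0$. Apply $\Delta$ to the identities
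$$p_0=h_0+i_0+i_1,\qquad p_1=h_1+i_1+i_2,\qquad p_2=h_2+i_2+q\,i_0,$$
and solve for $\Delta i_1$. ∎

**Proposition 4.2.** *Let $W_\lambda$ be a regular cobordism with one 2-handle, and let $\mathfrak z$ be a torsion spin$^c$ structure on $Y_\lambda$. The joint image*
$$I=\sum_{[\xi]_\lambda=\mathfrak z}\operatorname{im}f_{\lambda,\xi}\ \subset\ H^-(Y_\lambda,\mathfrak z)$$
*has the same dimension in each degree in the two theories.*

*Proof.* By Lemma 2.1(b), any large $m$ has the property that $U^m$ kills the torsion of $\mathbf H$, of $\mathbf H_\lambda$, and of $\mathbf H_\kappa$ for all large $r$. Fix such an $m$. Call a map *small* if its image is divisible by $U^{m+1}$.

There is a number $D$, independent of large $r$, such that:

- $f_{\lambda,\xi}$ and $G_\xi$ are small unless $|a(\xi)|\le D$;
- $g_{\kappa,\xi}$ is small unless $-D\le a(\xi)\le\kappa+D$.

For $f_{\lambda,\xi}$ this is the finiteness in (F2). For $G_\xi$, fix $r_0$ with $\lambda+r_0>0$. Then $G_\xi$ factors through the corresponding map for the first $r_0$ handles, to which (F2) applies. For $g_{\kappa,\xi}$ outside the stated range, (1) and Lemma 2.1(b) place the image in degrees at most $C+1-D$ of the fixed module $\mathbf H$.

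Take $r$ much larger than $D+|\lambda|$. We label and regrade the triangle of Proposition 3.2 by rules that are the same in both theories. The labels are the torsion spin$^c$ structures on $Y_\lambda$.

- Leave $\mathbf H_\lambda$ unchanged.
- Each summand of $\mathbb B$ has a unique index $\xi$ with $-r/2<a(\xi)\le r/2$. Give it the label $[\xi]_\lambda$, and shift its grading so that $f_{\lambda,\xi}$ has degree $0$.
- Each summand of $\mathbf H_\kappa$ is $[\xi]_\kappa$ for a unique $\xi$ with $-D\le a(\xi)<\kappa-D$. Label and shift it so that $g_{\kappa,\xi}$ preserves labels and has degree $-1$.

The only other terms that may fail to be small are $G_\xi$ and $g_{\kappa,\tau_\kappa\xi}$ with $|a(\xi)|\le D$. Since $\tau_\kappa=t^r\tau_\lambda$, the latter lands in the summand of $\mathbb B$ with index $\tau_\lambda\xi$. So both terms preserve labels. By (6), they have degrees $0$ and $-1$.

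Lemma 4.1 now applies. By (I), the polynomials $p_j$ agree in the two theories, and hence so does $\Delta i_1$. Each summand of $\mathbb B$ carries at most one term of $\tilde f_\lambda$ that is not small. So, for the label $\mathfrak z$, the image of $\tilde f_\lambda$ modulo $U^{m+1}$ is the reduction of $I$.

It follows that $\Delta i_1$ equals $(1-q^{-2})$ times the Poincaré series of $I$ in all degrees above $C'-2m$, where $C'$ is independent of $m$. Letting $m\to\infty$ proves the proposition. ∎

## 5. One handle

**Proposition 5.1.** *Theorem B holds when $W=W_\lambda$ has one handle.*

*Proof.* By (F3) it suffices to treat $F^+_{W,\mathfrak t}$ on $H^+_d(Y,\mathfrak y)$, for a fixed degree $d$. Let $c=\langle c_1(\mathfrak t),K\rangle$.

Write $K$ as its connected sum with an unknot, presented as the closure of the $p$-braid $\sigma_1\cdots\sigma_{p-1}$. Blow up along the braid axis $E$. This gives
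$$W\#\overline{\mathbb{CP}}{}^2=W_1\cup_Z W_2 .$$
Here $W_1$ is the handle along $K'=K\#T_{p,1-p}$, with framing $\lambda'=\lambda-p^2$ and class $K+pE$. The cobordism $W_2$ is the handle along $E$. Both are regular for large $p$.

Extend $\mathfrak t$ with $\langle c_1,E\rangle=-1$. Let $\mathfrak z$ be its restriction to $Z$, let $\phi$ be the map of $W_1$, and put $c'=c-p$.

*The map $\phi$ is an isomorphism in both theories for large $p$.* We have $x(K')\le x(K)+(p-1)(p-2)$, so
$$|c'|+\lambda'+x(K')\le |c|+\lambda+x(K)+2-2p<1 .$$
In Heegaard Floer homology the claim is therefore Lemma 2.1(a).

In monopole Floer homology, (I) now shows that $H^-(Z,\mathfrak z)$ is isomorphic to $H^-(Y,\mathfrak y)$ shifted by $\deg\phi$. By Proposition 4.2, it equals the joint image. The other spin$^c$ structures on $W_1$ that restrict to $\mathfrak z$ have degrees $\deg\phi+jc'+j^2\lambda'$, with $j\ne0$. The differences $jc'+j^2\lambda'$ tend to $-\infty$ with $p$, uniformly in $j$, while the sources stay in a fixed finite list. So for large $p$ their images lie in $UH^-(Z,\mathfrak z)$. By Nakayama's lemma $\phi$ is onto, and by counting dimensions it is an isomorphism.

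Index the spin$^c$ structures on $W_2$ extending $\mathfrak z$ by the value $\langle c_1,E\rangle=2j-1$ on the union. By (F4),
$$F^+_{W_2,j}\circ\phi=U^{j(j-1)/2}F^+_{W,\mathfrak t_j},\qquad \langle c_1(\mathfrak t_j),K\rangle=c-2pj .$$
By (F2) and (F3), only finitely many spin$^c$ structures on $W$ act nontrivially on $H^+_d(Y,\mathfrak y)$. So for large $p$, only the term $j=0$ can be nonzero there.

Thus $\phi$ identifies the kernel of $F^+_{W,\mathfrak t}$ in degree $d$ with $\bigcap_j\ker F^+_{W_2,j}$ in degree $d+\deg\phi$. This intersection is the annihilator of a joint image for $W_2^\vee$. Proposition 4.2 finishes the proof. ∎

Together with (I), this shows that a single regular handle induces an isomorphism in a given degree in one theory exactly when it does in the other. In particular, **criterion (3) implies invertibility in both theories.**

## 6. Blowing up a handle

Let $(W_\lambda,\mathfrak t)$ be a regular cobordism with one 2-handle, attached along $K\subset Y$. Put $c=\langle c_1(\mathfrak t),K\rangle$, and choose integers $N\ge1$ and $P\ge2$.

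Blow up along $2N$ meridians of $K$. Then repeatedly blow up along a meridian of each newest circle, until there are $2N$ chains of length $P$ with framings $-2,\dots,-2,-1$. The handles of $W_\lambda\#2NP\,\overline{\mathbb{CP}}{}^2$ have classes
$$K-\sum_{j=1}^{2N}E_{j,1},\qquad E_{j,i}-E_{j,i+1}\ \ (1\le i<P),\qquad E_{j,P}.$$
Extend $\mathfrak t$ by $\langle c_1,E_{j,i}\rangle=\epsilon_j$, where $N$ of the signs $\epsilon_j$ are $+1$ and $N$ are $-1$. By (F4), the induced map is unchanged.

Write the blown-up cobordism as $V\cup V'$, where $V'$ consists of the $2N$ handles $E_{j,P}$. Blowing down identifies $V'$ with the reversed trace of $P$-framed surgery on $2N$ meridians of $K$, regarded as a link in $Y_\lambda$. The use of many parallel copies, half of each sign, resembles the 2-handle formula of Manolescu and Neithalath [MN].

**Proposition 6.1.** *The following hold in both theories.*

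(a) *If $\lambda<0$ and $2N>|c|+x(K)$, then $V$ is invertible for every $P$.*

(b) *Let $\lambda>0$ and let $d$ be given. For $N$ large, and then $P$ large, $V$ is regular with $b^+(V)=1$. Moreover $F_V$ maps $H^-_e(Y,\mathfrak y)$ isomorphically onto the corresponding degree of the target, for every $e\ge d$.*

*Proof.* First attach the $(-2)$-framed handles, in order along each chain. Each has negative self-linking, $c=0$ and $x=0$, so each is invertible by (3). The result is the connected sum of $Y$ with $2N$ lens spaces of order $P$.

The remaining handle of $V$ is attached along $K'=K\#O_1\#\cdots\#O_{2N}$. Here $O_j$ is the core of a Heegaard solid torus in the $j$th lens space. The capped core is
$$K'=K-\frac1P\sum_{j,i}E_{j,i},\qquad\text{so}\qquad \lambda'=\lambda-\frac{2N}P,\quad c'=c.\tag{7}$$
In both cases this handle is regular. By Proposition 5.1 it suffices to study it in Heegaard Floer homology.

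Consider the $k$th term of the mapping cone for $K'$. The knot complex of $O_j$ has one generator in each spin$^c$ structure. Its Alexander grading has absolute value at most $1/2$, since $x(O_j)=0$. The $j$th chain contributes $-1/P$ to $\lambda'$ and $-\epsilon_j$ to $c'$. So the grading of the generator in the $k$th term is congruent to $-\epsilon_j/2-(2k+1)/(2P)$ modulo $\mathbb Z$. It therefore equals
$$\alpha_k=\frac12-\frac{2k+1}{2P}+\Big\lfloor\frac kP\Big\rfloor .$$

By the Künneth formula, the $k$th complexes $\mathcal A_k\subset\mathcal B_k$ for $K'$ are, up to grading shift, those for $K$ at the Alexander grading
$$a_k=\frac{c+(2k+1)\lambda'}2-2N\alpha_k=\frac{c+(2k+1)\lambda}{2}-N-2N\Big\lfloor\frac kP\Big\rfloor .\tag{8}$$
So (2) applies with $a_k$ and $x=x(K)$.

In case (a), $2a_k<-x$ for $k\ge0$, and $2a_k>x$ for $k<0$. As in Lemma 2.1, the quotient of the cone by $\mathcal B_0$ is acyclic.

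In case (b), take $P\gg N$, so that $\lambda'>0$. Let $s_k$ be the shift of $\mathcal B_k$ in the cone, measured from the absolute grading on $CF^-(Y)$. By (1), the degree of the $k$th handle map increases by $c+(2k+1)\lambda'$ in passing from $k$ to $k+1$. The Maslov grading of the generator for each $O_j$ changes by $-2\alpha_k$, because $v$ and $h$ are both isomorphisms for $O_j$ at Alexander grading $\alpha_k$. Hence
$$s_{k+1}-s_k=2a_k .$$

The quotient of the cone by $\mathcal B_0$ is the direct sum of a right half, which contains the $\mathcal A_k$ with $k\ge0$, and a left half. Consider the right half. By (8), there are $k_1\le k_2<P$, both equal to $N/\lambda+O(1)$, such that $h$ is a quasi-isomorphism for $0\le k<k_1$ and $v$ is one for all $k>k_2$.

The terms $\mathcal A_k,\mathcal B_{k+1}$ with $0\le k<k_1$ form an acyclic subcomplex. So do the terms $\mathcal A_k,\mathcal B_k$ with $k>k_2$. The remaining terms have $k_1\le k\le k_2$, and for these
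$$s_k-s_0=2\sum_{0\le i<k}a_i=-N^2/\lambda+O(N).$$

The left half is symmetric. There $a_k=(c+(2k+1)\lambda)/2+N$ for $-P\le k<0$. The remaining terms have $k=-N/\lambda+O(1)$ and satisfy the same estimate.

Before shifting, all these complexes have a common upper bound on their degrees. So the homology of the quotient lies in degrees at most $s_0-N^2/\lambda+O(N)$. For large $N$, the inclusion of $\mathcal B_0$ is therefore an isomorphism on homology in all degrees at least $s_0+d$. ∎

## 7. Proof of Theorem B

Let $L=L_1\cup\dots\cup L_\ell\subset Y'$ be a framed link with rationally null-homologous components. Write $Y'(P)$ for the surgery on $L$ with every framing increased by $P$.

**Lemma 7.1.** *Let $J\subset Y'\setminus L$ be a knot that is rationally null-homologous in $Y'$. Let $\eta$ be the class, in the exterior of $L\cup J$, of a punctured rational Seifert surface for $J$, scaled to pair to $1$ with the meridian of $J$. Then in $Y'(P)$*
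$$x(J)\le\|\eta\|+O(1/P),$$
*where $\|\cdot\|$ is the Thurston norm of the exterior of $L\cup J$.*

*Proof.* Let $\eta_j$ be the analogous classes for the $L_j$. The class $\eta+\sum\varepsilon_j\eta_j$ pairs to zero with all the surgery slopes when $\varepsilon$ solves a linear system with fixed right side and matrix $P\cdot\mathrm{Id}+O(1)$. Thus $\varepsilon_j=O(1/P)$. A norm-minimizing surface for a multiple of this class can be capped by disks in the surgery solid tori. Now use the triangle inequality. ∎

Let $V_P:Y'(P)\to Y'$ be the reversed trace of this surgery. Its handles are attached along meridians of the $L_j$. Its capped cocores $\Sigma_j$ satisfy $\Sigma_i\cdot\Sigma_j=-P\delta_{ij}+O(1)$. The next proposition replaces its $\ell$ handles by one.

**Proposition 7.2.** *Let $\mathfrak t_P$ be spin$^c$ structures on $V_P$ with $\langle c_1(\mathfrak t_P),\Sigma_j\rangle=\pm P+O(1)$, the signs being independent of $P$. Then Theorem B holds for $(V_P,\mathfrak t_P)$ when $P$ is large.*

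*Proof.* Orient the $\Sigma_j$ so that $\langle c_1(\mathfrak t_P),\Sigma_j\rangle=-P+O(1)$. Let $e_j$ be the cores, oriented so that their capped classes are dual to the $\Sigma_j$. For $1\le m\le P/4$, put
$$\mathfrak t'=\mathfrak t_P+m\sum_jPD[e_j].$$

*Step 1: $(V_P,\mathfrak t')$ is invertible for a fixed large $m$.* Attach the handles of $V_P^\vee$ one at a time. The $j$th has capped core $\Sigma_j+\sum_{i<j}O(1/P)\Sigma_i$. For this handle
$$\lambda=-P+O(1),\qquad c=-P+2m+O(1),\qquad x=O(1),$$
the last by Lemma 7.1. The constants do not depend on $m$ or $P$. Thus $|c|+\lambda+x=-2m+O(1)$. Fix $m$ so that (3) holds for every handle and all large $P$.

*Step 2: an auxiliary handle.* Let $J$ be a band sum of $m$ parallel copies of each oriented attaching circle of $V_P$, with the bands disjoint from the meridian disks. In $Y'$, the knot $J$ bounds a disk meeting $L$ in $Q=m\ell$ points. Attach a handle along $J$ with framing $-Q$ relative to this disk.

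Ordering the handles in the two ways gives
$$\mathcal V=V_P\cup W_S=W_J\cup W_* .$$
Here $W_S$ is the trace of $(-Q)$-surgery on an unknot in $Y'$, and it contains a sphere $S$ of square $-Q$. The cobordism $W_J$ is the single handle along $J\subset Y'(P)$, and $W_*$ consists of the remaining handles. All of these are regular and negative definite. In $H_2(\mathcal V,Y'(P);\mathbb Z)$, the core of the $J$-handle is
$$e_J=S+m\sum_je_j .$$

Let $\mathfrak u$ extend $\mathfrak t_P$ with $\langle c_1(\mathfrak u),S\rangle=Q$, and put $\mathfrak u'=\mathfrak u+PD[e_J]$. Then $\mathfrak u'$ extends $\mathfrak t'$, and $\langle c_1(\mathfrak u'),S\rangle=-Q$. The two structures have the same restriction to $W_*$. Writing $\Gamma$ for the map of this common restriction, we get
$$F_{W_S,\mathfrak u'}\,F_{V_P,\mathfrak t'}=\Gamma\,F_{W_J,\mathfrak u'},\qquad F_{W_S,\mathfrak u}\,F_{V_P,\mathfrak t_P}=\Gamma\,F_{W_J,\mathfrak u}.\tag{9}$$
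Both maps of $W_S$ are isomorphisms, by (3).

*Step 3: $(W_J,\mathfrak u')$ is invertible.* Inverting the matrix $(\Sigma_i\cdot\Sigma_j)$ gives $e_i\cdot e_j=O(1/P)$ and $\langle c_1(\mathfrak t'),e_j\rangle=1+O(1/P)$. The punctured disk bounded by $J$ has Euler characteristic $1-Q$. So for $(W_J,\mathfrak u')$, using Lemma 7.1,
$$\lambda=-Q+O(1/P),\qquad c=-Q+m\ell+O(1/P)=O(1/P),\qquad x(J)\le Q-1+O(1/P).$$
Hence $|c|+\lambda+x(J)\le-1+O(1/P)$, and (3) holds for large $P$.

The first equation of (9) now shows that $\Gamma$ is an isomorphism in both theories. The second identifies $F_{V_P,\mathfrak t_P}$, up to homogeneous isomorphisms, with the single-handle map $F_{W_J,\mathfrak u}$. Apply Proposition 5.1. ∎

*Proof of Theorem B.* By (F3) it suffices to treat $H^-$. We induct on $b^+(W)$.

Suppose first that $W:Y\to Y'$ is negative definite, with handles $K_1,\dots,K_n$. Apply the construction of §6 to each $K_i$, with parameter $N_i$ and a common $P$. Postpone all the handles $E_{j,P}$ to the end. The blow-up of $W$ becomes
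$$V_1\cup\dots\cup V_n\cup V_P .$$
Here $V_i$ is the cobordism $V$ for the handle $K_i$, attached after $V_1,\dots,V_{i-1}$. The last piece $V_P$ is as above, for the link $L\subset Y'$ consisting of $2N_i$ meridians of each $K_i$.

Choose the $N_i$ in order. Once $N_1,\dots,N_{i-1}$ are fixed, the outgoing end of $V_{i-1}$ is $P$-surgery on a fixed link in a fixed manifold. So the number $x(K_i)$ in that end is bounded as $P\to\infty$, by Lemma 7.1.

The capped core of the $K_i$-handle there is the orthogonal projection of $K_i$ away from the classes $K'_1,\dots,K'_{i-1}$ of (7). The Gram matrix of these classes converges to that of $K_1,\dots,K_{i-1}$. Their pairings with $K_i$ and with $c_1$ do not depend on $P$. So the number $c$ for this handle is also bounded, and its framing is negative. By Proposition 6.1(a), we may fix $N_i$ so that $V_i$ is invertible for all large $P$.

Let $K_i^*$ be the basis dual to the capped cores of $W$. The capped cocore of a last handle $E_{j,P}$ belonging to $K_i$ is
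$$\Sigma_j=K_i^*-(E_{j,1}+\dots+E_{j,P}),$$
since this class pairs to $1$ with that handle and to $0$ with all the others. Thus $\langle c_1,\Sigma_j\rangle=-\epsilon_jP+O(1)$. Proposition 7.2 applies, and proves the negative definite case.

Now suppose $b^+(W)>0$, and fix a degree $d$. Choose a primitive integer combination of the cores with positive square. After handle slides it is the first handle. Apply Proposition 6.1(b) to this handle. A blow-up of $W$ becomes $V\cup W''$, where $W''$ is regular and $b^+(W'')=b^+(W)-1$. In each theory, the rank of $F_W$ in degree $d$ equals the rank of $F_{W''}$ in degree $d+\deg F_V$. The inductive hypothesis finishes the proof. ∎

## 8. Proof of Theorem A

Let $\mathfrak y$ be torsion. Say that $(Y,\mathfrak y)$ has a *top class* $\mathbf 1$ if the highest nonzero degree of $H^-(Y,\mathfrak y)$ is one-dimensional, spanned by $\mathbf 1$. By (I), this condition does not depend on the theory. By (F3), a top class of $-Y'$ is a functional $\varepsilon$ on $H^+(Y')$ that detects its one-dimensional bottom degree.

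If $W:Y\to Y'$ has $b^+(W)\ge2$, and $Y$ and $-Y'$ have top classes, put
$$n(W)=\varepsilon\big(F^{\rm mix}_{W,\mathfrak t}(\mathbf 1)\big)\in\mathbb F .$$

**Lemma 8.1.** *If $W$ is also regular, then $n(W)$ is the same in the two theories.*

*Proof.* Both values vanish unless $F^{\rm mix}_W(\mathbf 1)$ lies in the bottom degree, so assume that it does. Then $n(W)=1$ exactly when $F^{\rm mix}_W(\mathbf 1)\ne0$.

As in the last proof, write a blow-up of $W$ as $V\cup_ZW''$. Here $W''$ is regular, $b^+(V)=1$, $b^+(W'')\ge1$, and $F_V(\mathbf 1)$ spans $H^-_e(Z)$ for some $e$. By (F4) and (F7),
$$F^{\rm mix}_W(\mathbf 1)=F^+_{W''}\,\delta^{-1}F_V(\mathbf 1).$$
By (F6), $F_V(\mathbf 1)$ lies in the image of $\delta$, and $F^+_{W''}$ vanishes on $\ker\delta$. So on $H^+_{e+1}(Z)$, the map $F^+_{W''}$ factors through the surjection $\delta$ onto $\mathbb F\cdot F_V(\mathbf 1)$. Therefore $n(W)$ is the rank of $F^+_{W''}$ in degree $e+1$. Apply Theorem B. ∎

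It remains to remove the insertion $\zeta$, and then the 1-handles and 3-handles.

### 8.1. Reduction to $\zeta=1$

By linearity, take $\zeta=U^k\gamma_1\wedge\dots\wedge\gamma_l$, where the $\gamma_i$ are part of a basis of $H_1(X)/\mathrm{Tors}$.

Surgery on a loop representing $\gamma_1$ preserves $b^+$. It changes the invariant with insertion $\gamma_1\wedge\zeta'$ into the invariant of the new manifold with insertion $\zeta'$. For $SW$ this is [OS00, Proposition 2.2]. For $\Phi$ it follows from the composition law. The relative invariant of $D^2\times S^2$ in $HF^-(S^1\times S^2)$ is $\gamma_1$ times that of $S^1\times D^3$, and the gluing is unique because $\gamma_1$ is primitive.

A blow-up with $\langle c_1,E\rangle=3$ absorbs a factor of $U$, by (F4). So we may assume $\zeta=1$.

### 8.2. Two facts about top classes

A 1-handle takes a top class to a top class. Indeed, its map is injective, because a 2-handle cancels it. The map has degree $1/2$, and summing with $S^1\times S^2$ tensors $HF^-$ with $\mathbb F_{(1/2)}\oplus\mathbb F_{(-1/2)}$. By (I), the conclusion holds in both theories.

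Next, let $C_p\subset S^1\times S^2$ be the $(p,1)$ torus knot, of winding number $p\ge1$. *Every integer surgery on $C_p$ is an L-space.* To see this, note that all such surgeries have $|H_1|=p^2$, and that the surface framing gives $L(p,1)\#-L(p,1)$. Consider the $\widehat{HF}$ surgery triangle for two consecutive framings. The generator of $H_1(S^1\times S^2)$ acts with rank one on $\widehat{HF}(S^1\times S^2)=\mathbb F^2$, and it is torsion in both adjacent cobordisms. So both adjacent maps have rank at most one. By exactness both have rank one. Hence $\dim\widehat{HF}$ is independent of the framing, which proves the assertion.

### 8.3. Passing to a regular cobordism

Write $X=B\cup W\cup B'$, where $B$ and $B'$ are 1-handlebodies and $W:Y\to Y'$ consists of 2-handles along a link $L$. By §8.2 and (F7), the invariant of $(X,\mathfrak s)$ is $n(W)$ in either theory. Let $b=b_1(X)$. Note that $H_1(W)\cong H_1(X)$.

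**Two auxiliary links.** Let $Y=\#^gS^1\times S^2$. After sliding 1-handles, the circles of the first $g-b$ summands are torsion in $H_1(X)$. Choose $p\geq1$ that kills this torsion. Let $C$ consist of a copy of $C_p$ in each of these summands, disjoint from $L$.

We may also regard $C$ as a link in $Y'$. Its components are null-homologous in $W$, and $H_1(W)$ is the quotient of $H_1(Y')$ by the meridians of $L$. So after an isotopy of $C$ in $Y$ that crosses $L$, every component of $C$ is null-homologous in $Y'$.

Turning $X$ upside down, choose in the same way a link $C^*$, disjoint from $L\cup C$. It is standard in $Y'$, and its components are null-homologous in $Y$.

**Framings.** The meridians of $C^*$ are torsion in $H_1(Y'\setminus C^*)$, as the punctured 2-spheres show. So the components of $C$ are rationally null-homologous in $Y'\setminus C^*$.

Attach handles to $Y'$ along the components of $C$, one at a time. At each step choose a rational Seifert surface that misses $C^*$. Take the framing so negative that (3) holds when $x$ is estimated by this surface and $|c|\le1$. Then extend the spin$^c$ structure with $|c|\le1$.

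We obtain a negative definite, regular, invertible cobordism $A'$ starting at $Y'$. Since the surfaces miss $C^*$, the same handles remain regular and invertible after any surgery on $C^*$, for every spin$^c$ structure with torsion ends and the same values of $c$.

The symmetric construction for $C^*$, turned around, gives a negative definite, regular, invertible cobordism $A$ ending at $Y$. Its handles remain invertible after any surgery on $C$. Put
$$\mathcal W=A\cup W\cup A'.$$
By (F7), $n(\mathcal W)=n(W)$.

**Reordering the handles.** The three groups of handles in $\mathcal W$ are attached along disjoint links. Attach them in the opposite order:
$$\mathcal W=D\cup\widetilde W\cup D'.$$
Here $D$ consists of the $C$-handles, $\widetilde W:Z\to Z'$ of the $L$-handles, and $D'$ of the $C^*$-handles.

We claim that $F_D(\mathbf 1)$ is a top class of $Z$. Let $D_0:Y\to Y(C)$ be the trace of surgery on $C$. Let $\widetilde A:Z\to Y(C)$ consist of the $C^*$-handles. Then $A\cup D_0=D\cup\widetilde A$, and both $A$ and $\widetilde A$ are regular and invertible. So it suffices to show that $F_{D_0}(\mathbf 1)$ is a top class of $Y(C)$.

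The manifold $B\cup D_0$ is a rational homology ball with $b$ further 1-handles attached. By §8.2, the boundary of this rational ball is a connected sum of L-spaces, and hence an L-space. Its correction term vanishes in every spin$^c$ structure that extends over the ball [OS03, §9]. The map of the ball has degree $0$, and it is nonzero by (F6). By (I), it therefore takes $\mathbf 1$ to a top class in both theories. The 1-handles preserve top classes, so the claim follows.

The same argument shows that $D'^{\vee}$ takes $\mathbf 1$ to a top class of $-Z'$. It also shows that $b_1(Z)=b_1(Z')=b$.

The maps $H_1(Z)\to H_1(\widetilde W)\to H_1(\mathcal W)\cong H_1(X)$ are onto, and the outer groups have rank $b$. The same holds for $Z'$. Thus $\widetilde W$ is regular, and spin$^c$ structures glue uniquely along $Z$ and $Z'$.

Let $k$ be the number of components of $C\cup C^*$. The intersection forms of $D$ and $D'$ vanish, so $\sigma(\widetilde W)=\sigma(\mathcal W)=\sigma(X)-k$. An Euler characteristic count shows that $L$ has $b_2(X)+k$ components. Hence $b^+(\widetilde W)=b^+(X)\ge2$.

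Now (F7) gives, in each theory,
$$n(W)=n(\mathcal W)=n(\widetilde W).$$
By Lemma 8.1, the last number is the same in the two theories. This proves Theorem A. ∎
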